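# Compact components of relative character varieties: classification and linearization

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every noncompact simple Lie group, and all but finitely many punctured surfaces, we classify the compact components of the relative character varieties, with arbitrary boundary conditions. On these surfaces they occur exactly in genus zero and for Hermitian groups, the exceptional ones included. For boundary classes in the basic elliptic domain we identify them symplectically with explicit Kähler quotients. The identification adapts Alekseev's linearization of nonlinear moment maps to noncompact groups. It also supplies the last step of the classification.

## 1. Introduction

Let $G$ be a connected noncompact simple Lie group with trivial centre, and put $d=\dim G$. Fix a maximal compact subgroup $K$, the Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$, and the base point $o\in G/K$. Let $\Sigma=\Sigma_{g,n}$ have genus $g$, $n\ge1$ punctures and $\chi(\Sigma)<0$, with peripheral loops $c_1,\dots,c_n$.

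Let $\mathfrak X(\Gamma)$ be the quotient of $\mathrm{Hom}(\Gamma,G)$ that identifies representations whose orbit closures meet. As in [TT], a *relative character variety* is a fibre of the boundary map $\mathfrak X(\pi_1\Sigma)\to\mathfrak X(\mathbb Z)^n$.

### Previous results

- For $\mathrm{PSL}_2\mathbb R$, compact components were found by Benedetto–Goldman [BG] and Deroin–Tholozan [DT]. The latter showed that they are symplectomorphic to $\mathbb{CP}^{n-3}$. Mondello [Mo] classified the compact components for this group.
- Tholozan–Toulisse [TT] constructed compact components for $\mathrm{SU}(p,q)$, $\mathrm{Sp}(2k,\mathbb R)$ and $\mathrm{SO}^*(2k)$, and Feng–Zhang [FZ] for $\mathrm{SO}_0(2,q)$. For suitable weights, both papers describe components as GIT quotients.
- Wu [Wu] obtained compact components for real forms of $\mathrm{GL}_k\mathbb C$ from local systems of minimal energy. He proved that these particular local systems are unitary in positive genus.

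The problem of classifying all compact components is discussed in [Ma, §1.4]. To my knowledge it had been solved for no group of higher rank, and the symplectic type of the known components had been determined only for $\mathrm{PSL}_2\mathbb R$.

### New results

An element of $G$ is *stably elliptic* if it has exactly one fixed point in $G/K$. Let $E$ be the set of such elements.

Suppose $G$ is Hermitian. Choose one of the two invariant complex structures on $G/K$, and put $r=\dim_{\mathbb C}G/K$. At its fixed point, $a\in E$ has eigenvalues $e^{i\theta_1},\dots,e^{i\theta_r}$ with $0<\theta_k<2\pi$. We call the $\theta_k$ the *angles* of $a$ and write $\Theta(a)=\sum\theta_k$. Let
$$R_n=\{(a_1,\dots,a_n)\in E^n: a_1\cdots a_n=1\}\subset \mathrm{Hom}(\pi_1\Sigma_{0,n},G).$$
Extending the terminology of [DT], call a point of $R_n$ **supra-maximal** if its connected component in $R_n$ contains a tuple in $K^n$ with $\sum_i\Theta(a_i)=2\pi r$.

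**Theorem A (classification).**

1. If $g\ge1$, no relative character variety has a compact component. For $\Sigma_{1,1}$ we assume here that the boundary class is stably elliptic.
2. If $G$ is Hermitian and $g=0$, the supra-maximal representations form a nonempty open set, which therefore contains Zariski dense representations. They form a compact union of components in each relative character variety that they meet. They send every homotopically nontrivial simple closed curve into $E$.
3. Let $g=0$ and $n>4d$. If a relative character variety has a compact component, then $G$ is Hermitian, and the component consists of representations that are supra-maximal for one of the two complex structures. For stably elliptic boundary classes, $n\ge 2d$ suffices.

For the second theorem, let $z\in\mathfrak k$ be the central element such that $J=\mathrm{ad}\,z|_{\mathfrak p}$ is the complex structure. For $x\in\mathfrak k$ write $\mathrm{ad}\,x|_{\mathfrak p}=JH_x$, with $H_x$ Hermitian. Put
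$$\mathcal A=\{x\in\mathfrak k:0<H_x<2\pi\},\qquad D=\mathrm{Ad}(G)\mathcal A,\qquad E^+=\exp D,$$
and $q(v)=\frac12[v,[v,z]]\in\mathfrak k$ for $v\in\mathfrak p$.

**Theorem B (linearization).** Let $G$ be Hermitian, $n\ge3$, and $\lambda_1,\dots,\lambda_n\in\mathcal A$. Let $M(\lambda)$ be the space of conjugacy classes of supra-maximal tuples with $a_i$ conjugate to $e^{\lambda_i}$. With its Goldman form, $M(\lambda)$ is isomorphic to the Kähler quotient
$$\Big\{(x,v)\in K\lambda_1\times\dots\times K\lambda_n\times\mathfrak p^{n-2}:\ \sum x_i+\sum q(v_j)=2\pi z\Big\}\Big/K .$$
The isomorphism is a homeomorphism that is symplectic on each orbit-type stratum. In particular, $M(\lambda)$ is connected or empty.

For $\mathrm{PU}(p,1)$ one has $E^+=E$, so Theorem B describes every compact component when $n>4d$. In general, up to $2r$ entries of a supra-maximal tuple may lie outside $E^+$, and Theorem B does not cover those tuples.

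The bound $4d$ is not claimed to be optimal, but some bound is needed. In $\mathrm{SO}_0(4,1)$, two stably elliptic elements of given classes with distant fixed points have loxodromic product. So for $n=3$ this non-Hermitian group has compact relative character varieties.

### Method

Alekseev [A] linearizes a group-valued moment map by subtracting the pullback of a universal 2-form. He then applies Moser's argument in the deformation parameter. We use the 2-form of [AMM] and rescale products as in [AM]. For noncompact $G$, we need a domain on which the logarithm of a product exists and the Moser flow is complete. Causal geometry provides both (§§4–5). The classification combines this with Hitchin's Hessian computation [Hi], applied at a maximum of the energy (§§6–7).

## 2. Preliminaries

Let $B$ be the Killing form and $(\cdot,\cdot)=-B$. Let $\langle\cdot,\cdot\rangle$ and $|\cdot|$ be the associated $K$-invariant Euclidean product and norm.

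**Stably elliptic elements** (see [HN]). An element lies in $E$ if and only if its centralizer is compact. The set $E$ is open and is diffeomorphic to $G\times_K(K\cap E)$. If $E\neq\emptyset$, a maximal torus $T\subset K$ is a Cartan subgroup.

Moreover, $E$ is the interior of the set of elements whose adjoint eigenvalues all have modulus one. Indeed, let $s\exp(e)\notin E$ be the Jordan decomposition of such an element. The centralizer of $s$ is noncompact. Its Lie algebra contains a hyperbolic $h\ne0$, which we take in an $\mathfrak{sl}_2$-triple with $e$ if $e\ne0$. For $t\neq0$, the element $s\exp(e+th)$ has an eigenvalue off the unit circle.

**Character varieties.** By [RS], $\mathfrak X(\pi_1\Sigma)$ is locally compact and Hausdorff, and each orbit closure contains a unique closed orbit. The closed orbits over a compact set all meet one compact set of representations. The quotient map has connected fibres. Hence the preimage of a component of a relative character variety is connected. It is semialgebraic, so it is path connected.

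We also use the standard formula for the differential of the relator [Go]. When the $a_i$ move in their conjugacy classes, the right-translated differential of $\prod a_i$ has as image the orthogonal complement of the common centralizer of the $a_i$ in $\mathfrak g$. The same holds when commutators of free variables are included in the product.

In the rest of §2 and in §§3–5, $G$ is Hermitian.

**The basic domain.** The group $K$ acts faithfully on $\mathfrak p$. Taking unitary logarithms shows that $\exp:D\to E^+$ is a diffeomorphism and that $E^+$ is open and closed in $E$. Also $e^{2\pi z}=1$.

An element of $K\cap E$ whose angles are all less than $\pi$ lies in $E^+$. Indeed, its unitary logarithm acts on $\mathrm{End}(\mathfrak p\otimes_{\mathbb C}\mathfrak p)$ with eigenvalues in $i(-2\pi,2\pi)$. It therefore annihilates the curvature tensor, and so lies in $\mathfrak k$. Thus
$$\Theta(a)\ge\pi\quad\text{for }a\in E\setminus E^+. \tag{1}$$

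Let $E_\varepsilon$ be the set of $a\in E$ with all angles in $[\varepsilon,2\pi-\varepsilon]$. Nonpositive curvature gives
$$\mathrm{dist}(p,ap)\ge2\sin(\varepsilon/2)\,\mathrm{dist}(p,\mathrm{Fix}\,a)\qquad(a\in E_\varepsilon). \tag{2}$$
In particular $E_\varepsilon$ is closed in $G$.

**Cones.** There is a closed, pointed, convex, $\mathrm{Ad}(G)$-invariant cone $W\subset\mathfrak g$ with
$$W\cap\mathfrak k=\{x:H_x\ge0\},\qquad \operatorname{int}W=\mathrm{Ad}(G)\{x\in\mathfrak k:H_x>0\}$$
(see [V] and [P, §2.1]). Averaging over $\exp\mathbb Rz$ gives $\mathrm{pr}_{\mathfrak k}W\subset W$. Averaging over $K$ and using pointedness gives $c>0$ with
$$\operatorname{tr}H_{\mathrm{pr}_{\mathfrak k}X}\ge c|X|\qquad(X\in W). \tag{3}$$

For $y\in\mathfrak k$ we have $(y,q(v))=\frac12\langle H_yv,v\rangle$. Nonpositivity of the holomorphic bisectional curvature says that $H_{q(v)}\ge0$.

Let $C$ be the convex cone generated by $q(\mathfrak p)$. By diagonalizing $\sum v_j\otimes v_j$, every element of $C$ is a sum of $2r$ values of $q$. Since $(z,q(v))=|v|^2/2$, the cone $C$ is closed. It is therefore the dual cone of $W\cap\mathfrak k$. From $\mathrm{pr}_{\mathfrak k}W\subset W$ we obtain, by duality,
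$$\mathrm{pr}_{\mathfrak k}\big(\mathrm{Ad}(G)C\big)\subset C. \tag{4}$$

We shall often use the following monotonicity property. Along a unitary path with generator $JH$, where $H\ge0$, the continuously lifted eigenangles are nondecreasing, and their sum grows at the rate $\operatorname{tr}H$. They increase strictly if $H>0$.

**Lemma 1.** Let $w=a_1\cdots a_m\in K\cap E$, and suppose that some $a_j\in E$ fixes $e^vo$, where $v\in\mathfrak p$. For small $|t|$ there are smooth paths $a_i(t)$ of conjugates of $a_i$, starting at $a_i$, with $\prod a_i(t)=we^{tq(v)}$.

*Proof.* The common centralizer of the $a_i$ fixes $o$ and $e^vo$. So it lies in $K$ and centralizes $v$. Let $T_0$ be a maximal torus of it, and let $L=Z_G(T_0)$, a connected reductive group. Then $a_i\in L$ and $z,v\in\mathfrak l$.

The common centralizer of the $a_i$ in $\mathfrak l$ is $\mathfrak t_0$, the centre of $\mathfrak l$. Hence $(l_i)\mapsto\prod l_ia_il_i^{-1}$ is a submersion $L^m\to w[L,L]$ at the identity. Since $q(v)\in[\mathfrak l,\mathfrak l]$, the lemma follows. ∎

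## 3. Supra-maximal representations

Equivariant holomorphic maps appear in [DT, TT]. Here they give a characterization.

Make $\Sigma_{0,n}$ a punctured Riemann sphere, oriented so that $c_i$ acts near the $i$-th puncture by $\log x\mapsto\log x+2\pi \sqrt{-1}$. Let $\rho=(a_i)\in R_n$, and let $f:\widetilde\Sigma\to G/K$ be holomorphic and equivariant. Realize $G/K$ as a bounded circled domain centred at $\mathrm{Fix}\,a_i$. Then $a_i$ acts linearly as $e^{2\pi\sqrt{-1}\Lambda}$, with $0<\Lambda<1$.

The function $x^{-\Lambda}f(x)$ is single valued and $o(|x|^{-1})$, so it is holomorphic at $0$. The frames $x^\Lambda$ extend $f^*T(G/K)$ to a bundle $N_f$ on $\mathbb P^1$.

If $\sigma\ne0$ is a holomorphic section of $N_f$ over $\Sigma$, then $\log|\sigma|$ is subharmonic, by the sign of the bisectional curvature. Consequently
$$|\sigma|=O(|x|^{\beta_i})\text{ at the $i$-th puncture for all }i\quad\Longrightarrow\quad\sum\beta_i\le0. \tag{5}$$
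In particular $H^0(N_f)=0$.

Say that $\rho$ satisfies **(H)** if it admits such an $f$ with $\deg N_f=-r$. Then $N_f\cong\mathcal O(-1)^r$. So there is a section with a single simple pole, at the $i$-th puncture, with any prescribed residue. Applying (5) to it gives
$$\max\operatorname{angle}(a_i)+\sum_{l\ne i}\min\operatorname{angle}(a_l)\le2\pi. \tag{6}$$

By the Schwarz lemma, $f$ is Lipschitz for the hyperbolic metric, with a constant depending only on $G$. The $a_i$ therefore move the image of a fixed base point by a bounded amount. Hence *the representations satisfying (H) are bounded modulo conjugation*.

**Proposition 2.** A tuple in $R_n$ is supra-maximal if and only if it satisfies (H). In that case $\sum\Theta(a_i)\le2\pi r$.

*Proof.* *(H) is open.* Glue the flat $G/K$-bundle over $\Sigma$ to the charts $\{(x,u):x^\Lambda u\in G/K\}$ over the punctures. This gives a complex manifold over $\mathbb P^1$, in which $f$ is a section with normal bundle $N_f$. The gluing depends real-analytically on $\rho$, so near the section it extends to a holomorphic family. By Kodaira's theorem [Ko], a compact submanifold whose normal bundle has $H^1=0$ persists under deformation. The deformed curve is again a section, with normal bundle of the same degree.

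*(H) is closed in $R_n$.* Let $\rho_j\to\rho$, with maps $f_j$. By the Schwarz lemma and (2), a subsequence converges to an equivariant holomorphic map $f$. By the maximum principle, $x^{-\Lambda_j}f_j$ converges across each puncture. Hence $\deg N_f=-r$.

*Tuples in $K^n$.* In the domain centred at $o$, the function $|f|^2$ is subharmonic on $\Sigma$ and tends to $0$ at the punctures. So $f\equiv o$ and $\deg N_f=-\sum\Theta(a_i)/2\pi$. Thus (H) holds exactly when $\sum\Theta(a_i)=2\pi r$. It follows that supra-maximal tuples satisfy (H).

*The converse.* Let $\rho$ satisfy (H), with all angles at least $\varepsilon$. Consider the tuples in its component of $R_n$ with all angles at least $\varepsilon$. By (6) they lie in $E_\varepsilon^n$. They therefore form a closed set that is bounded modulo conjugation, and $\sum\Theta(a_i)$ attains a maximum on it.

At a maximum, conjugate so that $a_n$ fixes $o$. Suppose that some $a_j$ fixes $e^vo\neq o$. By Lemma 1 we can replace $a_n$ by $e^{tq(v)}a_n$, with $t>0$ small, keeping the other classes. No angle decreases and the sum increases, a contradiction. So the maximum is attained in $K^n$, where its value is $2\pi r$. ∎

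Supra-maximality is invariant under braid moves and cyclic rotation, directly from the definition.

**Proposition 3.** Let $(a_1,\dots,a_n)$ be supra-maximal, let $2\le j\le n-2$, and put $w=a_1\cdots a_j$. Then $(a_1,\dots,a_j,w^{-1})$ and $(w,a_{j+1},\dots,a_n)$ are supra-maximal.

*Proof.* The conclusion is an open condition. It is also closed among supra-maximal tuples: along a convergent sequence, (6) for the two halves keeps $w$ in a fixed $E_\varepsilon$. So it suffices to treat tuples in $K^n$.

Let $\Theta^+$ denote the sum of the eigenangles on $\mathfrak p$, taken in $(0,2\pi]$. Monotonicity gives
$$\Theta^+(w)\le\sum_{i\le j}\Theta(a_i),\qquad \Theta^+(w^{-1})\le\sum_{i>j}\Theta(a_i).$$
The left sides add up to $2\pi\big(r+\dim_{\mathbb C}\ker(w-1)|_{\mathfrak p}\big)$, and the right sides add up to $2\pi r$. Hence $w\in E$ and both inequalities are equalities. ∎

*Proof of Theorem A(2).* The supra-maximal set contains the tuple $a_i=e^{2\pi z/n}$. It is open and closed in $R_n$ and bounded modulo conjugation. This gives the assertion on components. After a braid move, every nontrivial nonperipheral simple closed curve is a product as in Proposition 3. ∎

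## 4. Causal paths

A piecewise $C^1$ path $\gamma$ in $G$ is *causal* if $\gamma^{-1}\gamma'\in W$. We need a quantitative form of the global hyperbolicity of $E^+$ proved in [HN].

Let $\gamma$ be a causal path in $E^+$. Lift its path of fixed points horizontally. This writes $\gamma=hkh^{-1}$ with $k\in\exp\mathcal A$ and $\xi=h^{-1}h'\in\mathfrak p$. Then
$$u:=\mathrm{Ad}(h^{-1})(\gamma^{-1}\gamma')=k^{-1}k'+(\mathrm{Ad}\,k^{-1}-1)\xi\ \in W. \tag{7}$$
The two summands lie in $\mathfrak k$ and $\mathfrak p$. So the angles of $\gamma$ are nondecreasing, and $\Theta(\gamma)'\ge c|u|$ by (3). Suppose $\gamma$ stays in $E_\varepsilon$, and let $\Delta\Theta$ be the increase of $\Theta$. Since $|u|\ge2\sin(\varepsilon/2)|\xi|$, we get
$$\int|u|\le\frac{\Delta\Theta}{c},\qquad \int|\xi|\le\frac{2\Delta\Theta}{c\,\varepsilon}. \tag{8}$$
The second integral is the distance travelled by the fixed point.

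It follows that causal paths in $E^+$ with endpoints in a compact subset of $E^+$ stay in a compact subset of $E^+$. Hence:

> **(∗)** In a continuous family of causal paths in $G$ with endpoints in $E^+$, the condition of being contained in $E^+$ is open and closed.

Let $m\ge2$. Let $P\subset D^m$ be the open set of $X=(X_1,\dots,X_m)$ whose *broken path*
$$e^{X_1}\cdots e^{X_{j-1}}e^{sX_j}\qquad(2\le j\le m,\ 0\le s\le1)$$
stays in $E^+$. Define $\ell:P\to D$ by $e^{\ell(X)}=e^{X_1}\cdots e^{X_m}$.

**Lemma 4.**

1. For $X$ in a compact subset of $D^m$, we have $tX\in P$ for all small $t>0$.
2. We have $tP\subset P$ for $0<t\le1$.
3. The map $X\mapsto(e^{X_1},\dots,e^{X_m},e^{-\ell(X)})$ identifies $P$ with the set of supra-maximal tuples whose first $m$ entries lie in $E^+$.

*Proof.* (1) The points of the broken path of $tX$ are $\exp t(X_1+\dots+sX_j+O(t))$. The expression in brackets stays in a compact subset of $\operatorname{int}W$.

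(2) Let $X\in P$. Suppose $(t_0,1]$ is a maximal interval on which $tX\in P$, with $t_0>0$. The path $t\mapsto\prod e^{tX_i}$ is causal. On $(t_0,1]$ its angles lie between the least angle of $e^{t_0X_1}$ and the greatest angle of $e^{\ell(X)}$. By (8) it stays in a compact subset of $E^+$, so its value at $t_0$ lies in $E^+$. By (∗), $t_0X\in P$. This contradicts maximality, since $P$ is open.

(3) By (1) and (2), $P$ is connected. It contains the point $X_i=2\pi z/(m+1)$, so it consists of supra-maximal tuples.

For the converse, by (∗) it suffices to treat a supra-maximal tuple in $K^{m+1}$. Start the broken path at $1$. Its lifted eigenangles increase strictly from $0$, and their final sum is
$$\sum_{i\le m}\Theta(a_i)=2\pi r-\Theta(a_{m+1})=\Theta(a_1\cdots a_m).$$
So none of them reaches $2\pi$. The broken path thus stays in $E$, and hence in $E^+$. ∎

By uniqueness of lifts along rays, $\ell$ agrees near $0$ with the Campbell–Hausdorff series.

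## 5. Linearization

Our convention for moment maps is $\iota_\xi\omega=d(\mu,\xi)$. We use two elementary tools.

**Moser's argument.** Let $t:\mathcal Y\to[0,1]$ be an invariant submersion. Let $\Omega$ be a closed invariant 2-form on $\mathcal Y$, nondegenerate on the fibres, with moment map $\mu$ taking values in an open set $\mathcal U$. If $(t,\mu):\mathcal Y\to[0,1]\times\mathcal U$ is proper, then the fibres over $0$ and $1$ are isomorphic Hamiltonian spaces.

Indeed, $\ker\Omega$ is spanned by an invariant vector field $V$ with $dt(V)=1$. It preserves $\Omega$ and $\mu$, so by properness its flow exists from $t=0$ to $t=1$ and back.

**Radial primitives.** Let $\sigma$ be a closed invariant 2-form on a star-shaped domain in a linear representation, extending smoothly to $0$. Suppose that $\iota_\xi\sigma=d(F,\xi)$ and $F(0)=0$. Let $\beta$ be the primitive given by the radial homotopy formula. It is invariant, it vanishes on the Euler field, and $\iota_\xi\beta=-(F,\xi)$. Its pullback under $(t,X)\mapsto tX$ is $t^2$ times a smooth form.

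Fix $\lambda_1,\dots,\lambda_m\in\mathcal A$. Let $\mathbb O=\prod\mathrm{Ad}(G)\lambda_i$, with Kirillov form $\omega_0$ and moment map $\sum X_i$. Let $\theta,\bar\theta$ be the left and right Maurer–Cartan forms, and let $\eta=\frac1{12}(\theta,[\theta,\theta])$. We use the following facts from [AMM], in the form valid for indefinite invariant metrics [ABM].

- The 2-form $\varpi=\frac12\int_0^1(\exp_s^*\bar\theta,\partial_s\exp_s^*\bar\theta)\,ds$ on $\mathfrak g$, where $\exp_s(X)=e^{sX}$, satisfies
$$d\varpi=-\exp^*\eta,\qquad \iota_\xi\varpi=\tfrac12\exp^*(\theta+\bar\theta,\xi)-d(\,\cdot\,,\xi).$$
- Put $a_i=e^{X_i}$ and $\Pi=a_1\cdots a_m$. The fusion form on the product of the conjugacy classes is $\omega=\omega_0+\kappa$, where
$$\kappa=\sum_iX_i^*\varpi+\tfrac12\sum_{j\ge2}\big((a_1\cdots a_{j-1})^*\theta,\ a_j^*\bar\theta\big).$$
On $\mathfrak g^m$ one has $d\kappa=-\Pi^*\eta$ and $\iota_\xi\kappa=\frac12\Pi^*(\theta+\bar\theta,\xi)-d(\sum X_i,\xi)$.
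- One has $\ker\omega\cap\ker d\Pi=0$. The restriction of $\omega$ to a fibre of $\Pi$ descends to the Goldman form. This fixes our normalization of that form.

Following [A], put $\tilde\omega=\omega-\ell^*\varpi$ on $P\cap\mathbb O$. It is closed and has moment map $\ell$. It is also nondegenerate. A vector in its kernel is killed by $d\ell$, by the moment map condition, and so lies in $\ker\omega\cap\ker d\Pi$.

**Proposition 5.** There is an isomorphism of Hamiltonian $G$-spaces
$$(P\cap\mathbb O,\ \tilde\omega,\ \ell)\ \cong\ \Big(\big\{X\in\mathbb O:\textstyle\sum X_i\in D\big\},\ \omega_0,\ \sum X_i\Big).$$

*Proof.* By Lemma 4, the set
$$\mathcal N=\{(t,X)\in[0,1]\times\mathbb O:\ t=0\text{ or }tX\in P\}$$
is open. The map $\mu(t,X)=t^{-1}\ell(tX)$ extends smoothly to it, with $\mu(0,X)=\sum X_i$.

The form $\kappa-\ell^*\varpi$ on $P$ is closed and has moment map $\ell-\sum X_i$. Let $\beta$ be its radial primitive, and put
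$$\Omega=\omega_0+d\big(t^{-1}(tX)^*\beta\big).$$
This is a smooth closed invariant form on $\mathcal N$ with moment map $\mu$. On the fibre $t=0$ it is $\omega_0$. On a fibre $t>0$ it is $t^{-1}$ times the pullback of the form $\tilde\omega$ for the orbits of the $t\lambda_i$. So it is nondegenerate on every fibre.

It remains to show that $(t,\mu):\mu^{-1}(D)\to[0,1]\times D$ is proper. Let $\mu$ range in a compact subset of $D$. For $t=0$, (3) bounds the $X_j$.

For $t>0$, monotonicity shows that the broken path of $tX$ lies in $E_{t\varepsilon}$, with $\varepsilon$ independent of $(t,X)$. Along it, $\Delta\Theta\le2\pi rt$. The factors $t$ cancel in the second estimate of (8), so the fixed point travels a uniformly bounded distance. It ends in a compact set, so $h$ in (7) stays in a compact set. This bounds $X_1$, since the path starts at $e^{tX_1}$. On the $j$-th segment $u=t\,\mathrm{Ad}(h^{-1})X_j$, so the first estimate of (8) bounds $X_j$.

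Finally, limits of such pairs $(t,X)$ lie in $\mathcal N$. This is trivial if the limit has $t=0$, and follows from (∗) otherwise. Moser's argument now applies. ∎

The next proposition upgrades Paradan's equality of moment polyhedra [P, Theorem C], in the diagonal case, to a symplectomorphism. For the related theorem on a single orbit, see Deltour [De].

**Proposition 6.** The slice $\{X\in\mathbb O:\sum X_i\in\mathfrak k\}$ is isomorphic, as a Hamiltonian $K$-space, to $Q\times\mathfrak p^{m-1}$, where $Q=\prod K\lambda_i$. The moment map of the latter is $\sum x_i+\sum q(v_j)$.

*Proof.* For $0<t\le1$ put $s=t^{-2}-1$. Parametrize $\prod\mathrm{Ad}(G)(\lambda_i+sz)$ by $(x,v)\in Q\times\mathfrak p^m$, through $X_i=e^{t\,\mathrm{ad}\,v_i}(x_i+sz)$. The maps
$$\nu=\mathrm{pr}_{\mathfrak k}\sum X_i-msz,\qquad \zeta=t\,\mathrm{pr}_{\mathfrak p}\sum X_i$$
extend smoothly to $t=0$, with values $\sum(x_i+q(v_i))$ and $-J\sum v_i$.

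Let $\omega_i$ be the Kirillov form of $\mathrm{Ad}(G)\lambda_i\cong K\lambda_i\times\mathfrak p$. Let $\beta$ be the radial primitive of the Kirillov form of $\mathrm{Ad}(G)z\cong\mathfrak p$. Then
$$\Omega=\sum_i\Big((x_i,tv_i)^*\omega_i+d\big(s\,(tv_i)^*\beta\big)\Big)$$
is smooth, closed and $K$-invariant on $[0,1]\times Q\times\mathfrak p^m$, with moment map $\nu$. On a fibre $t>0$ it is the Kirillov form, because that form, pulled back to $G$, is linear in $\lambda$. On the fibre $t=0$ it is the product form.

Let $\mathcal Y=\{\zeta=0\}$. For $t>0$, the sum $y=\sum X_i\in\mathfrak k$ has $H_y>0$ on $\mathcal Y$. So the form $(y,[\cdot,\cdot])$ is nondegenerate on $\mathfrak p$. Hence $0$ is a regular value of $\zeta$ on the fibre, and $\ker d\zeta$ is the symplectic complement of the symplectic subspace $\mathfrak p\cdot X$. For $t=0$, the equation $\sum v_i=0$ is regular and defines a symplectic subspace. Thus $\mathcal Y\to[0,1]$ is a submersion with symplectic fibres.

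Choose $0<\delta\le1$ with $H_{\lambda_i}\ge\delta$ for all $i$. Then $x_i-\delta z\in W$, and $(\mathrm{ad}\,v_i)^2$ is positive semidefinite on $\mathfrak k$. Therefore
$$(z,\nu)\ge(\delta+s)\,t^2\sum|v_i|^2/2\ \ge\ \delta\sum|v_i|^2/2 .$$
So $(t,\nu)$ is proper, and Moser's argument applies. Finally, an orthogonal change of the variables $v_i$ identifies $\{\sum v_i=0\}$ with $\mathfrak p^{m-1}$ and preserves $\sum q(v_i)$. ∎

*Proof of Theorem B.* Take $m=n-1$. By Lemma 4(3),
$$M(\lambda)=\{X\in P\cap\mathbb O:\ell(X)=2\pi z-\lambda_n\}/K_{\lambda_n}.$$
On this level set $\ell^*\varpi=0$, so $\tilde\omega$ induces the Goldman form. Propositions 5 and 6 identify the quotient with the reduction of $Q\times\mathfrak p^{n-2}$ at $2\pi z-\lambda_n$. The shifting trick gives the stated form. Connectedness follows because a proper moment map for a compact connected group on a connected manifold has connected fibres [LMTW]. ∎

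**Corollary 7.** Let $m\ge2r+1$. The map $\Pi:P\cap\mathbb O\to E^+$ is proper and has connected fibres. If $w$ is in its image and $v\in\mathfrak p$, then $w_t=e^{tq(v)}w$ is in its image for small $t\ge0$.

*Proof.* Propositions 5 and 6, with [LMTW], give the first assertion. They also show that, for $y\in\mathcal A$, the element $e^y$ is in the image exactly when $y\in\sum K\lambda_i+C$.

Write $w_t=h(t)e^{y(t)}h(t)^{-1}$, with $y(t)\in\mathcal A$ in a closed Weyl chamber of $\mathfrak t$. The path $w_t$ is real analytic, so its orbit type is constant for small $t>0$. There $y$ is smooth and $h$ can be chosen smooth, and $y$ is continuous at $0$. The computation (7) gives
$$y'=\mathrm{pr}_{\mathfrak t}\,\mathrm{Ad}(h^{-1}w^{-1})q(v).$$
This lies in $C$, by (4) and averaging over $T$. Hence $y(t)\in y(0)+C$. ∎

## 6. Maxima of the energy

Now $G$ is arbitrary. Let $\mathcal B(\Sigma)\subset\mathrm{Hom}(\pi_1\Sigma,G)$ be the set of representations lying over a compact component of their relative character variety.

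*The set $\mathcal B(\Sigma)$ is open.* Indeed, a compact component of a fibre has a relatively compact open neighbourhood in $\mathfrak X(\pi_1\Sigma)$ whose frontier misses that fibre. The frontier then misses all nearby fibres. So every component of a nearby fibre that meets the neighbourhood is compact.

**Proposition 8.** Let $\rho\in\mathcal B(\Sigma)$ satisfy $\rho(c_i)\in E$ for all $i$. Then $g=0$. If $n\ge2d$, then $G$ is Hermitian and $\rho$ is supra-maximal for one of the two complex structures.

*Proof.*

**Step 1: perturbation.** The conclusion is a closed condition on representations with stably elliptic boundary, so we may perturb $\rho$. First arrange that it has no invariant vector in $\mathfrak g$. The relator map is then a submersion, so all nearby boundary classes are realized by nearby representations.

Choose these classes to be those of regular elements $t_i\in T$ of finite order. For each of the finitely many proper Levi subgroups $L\supset T^{\mathbb C}$ of $G^{\mathbb C}$, fix a nontrivial character $\chi_L$. We may also require that $\prod_i\chi_L(w_it_i)\ne1$ for all $L$ and all Weyl group elements $w_i$.

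Then *no* representation with these boundary classes has an invariant vector in $\mathfrak g$. Such a vector would be elliptic, so the image would lie in a proper Levi subgroup. Applying $\chi_L$ to the surface relation would give a contradiction.

All these representations factor through the group $\Gamma$ of a compact hyperbolic orbifold $S$ of genus $g$ with $n$ cone points. If $g=0$, orient $S$ as in §3. Analysis on $S$ is equivariant analysis on a finite cover that is a closed surface. We have $H^0(\Gamma,\mathfrak g)=H^2(\Gamma,\mathfrak g)=0$, so the representation space is smooth.

The representations have closed orbits, because $\rho(c_1)\in E$, so they are reductive. By Corlette's theorem [C], each has an equivariant harmonic map to $G/K$. Since $H^0=0$, this map is unique and depends smoothly on the representation. Its energy $\mathcal E$ attains a maximum on our compact component. By connectedness, we may replace $\rho$ by a maximum point.

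**Step 2: variations.** This is Hitchin's computation [Hi], which we recall to fix the signs. The harmonic map splits the flat connection as $\nabla=A+\Phi$, where
$$F_A+\tfrac12[\Phi\wedge\Phi]=0,\qquad d_A\Phi=d_A{*\Phi}=0,\qquad \mathcal E=\|\Phi\|^2.$$
Let $\varphi=\Phi^{1,0}$, and let $K_S$ be the orbifold canonical bundle.

The first variation of $\mathcal E$ is twice the cup product with the $\nabla$-closed form $*\Phi$. At a critical point, Poincaré duality therefore gives $*\Phi=\nabla\psi$. The operator $\nabla^*\nabla$ is injective and preserves $\mathfrak k$ and $\mathfrak p$, while $\nabla^*{*\Phi}$ takes values in $\mathfrak k$. So $\psi$ takes values in $\mathfrak k$, and
$$d_A\psi=0,\qquad[\Phi,\psi]=*\Phi.$$

For $j\in\mathbb R$, let $\mathfrak k_j\subset\mathfrak k^{\mathbb C}$ and $\mathfrak p_j\subset\mathfrak p^{\mathbb C}$ be the holomorphic subbundles on which $\mathrm{ad}\,\psi=\sqrt{-1}\,j$. Call them *pieces*. Then $\varphi$ takes values in $\mathfrak p_1\otimes K_S$. Put $\mathfrak k_j^\sharp=\mathfrak p_{j+1}$ and $\mathfrak p_j^\sharp=\mathfrak k_{j+1}$.

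By the Kähler identities [S, §2], $H^*(\Gamma,\mathfrak g^{\mathbb C})$ is the sum over all pieces $V$ of the hypercohomology of the complexes
$$\mathrm{ad}\,\varphi:V\to V^\sharp\otimes K_S,$$
and the harmonic forms are the same. In particular $\mathbb H^0=\mathbb H^2=0$ for each piece.

Let $\alpha+\beta$ be a harmonic 1-form for $V=\mathfrak k_j$, with $\alpha\in\Omega^{0,1}(\mathfrak k_j)$ and $\beta\in\Omega^{1,0}(\mathfrak p_{j+1})$. Then $(a,b)=(\alpha+\bar\alpha,\beta+\bar\beta)$ is the derivative of a path of solutions $(A_t,\Phi_t)$. Differentiate the curvature equation twice and pair it with $\psi$. This gives
$$\tfrac12\mathcal E''=\|b\|^2-\int B(a\wedge[a,\psi])-\int B(b\wedge[b,\psi]).$$
Here $[a,\psi]=-j\,{*a}$ and $[b,\psi]=(j+1)\,{*b}$, and $B$ is negative on $\mathfrak k$. Hence
$$\tfrac12\mathcal E''=-j\,(\|a\|^2+\|b\|^2).$$

At a maximum, the complex of $\mathfrak k_j$ is therefore acyclic for every $j<0$. By Serre duality, so is the complex of $\mathfrak p_{-j-1}$. Put
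$$U=\mathfrak k_{<0}\oplus\mathfrak p_{>-1},\qquad\text{so that}\quad U^\sharp\cong U^*.$$
We have shown that *the complex of each piece of $U$ has zero hypercohomology.*

**Step 3: the genus.** For an orbifold bundle $V$, let $|V|$ be the bundle of invariant sections on the underlying curve. It has the same cohomology as $V$. Suppose that $V\ne0$ and that the isotropy groups fix no nonzero vector in its fibres. Then invariant sections vanish at the cone points, and
$$\deg|V|<\deg V,\qquad |V\otimes K_S|=|V|\otimes K_{|S|}(\text{cone points}). \tag{9}$$
This applies to every piece except $\mathfrak k_0$, and to their sums and subbundles. Indeed, the fixed space at a cone point is a compact Cartan subalgebra containing $\psi$, so it lies in $\mathfrak k_0$.

Let $Z$ be the kernel bundle of $\mathrm{ad}\,\varphi$ on $\mathfrak p_{>-1}$. It is nonzero: it contains the values of $\varphi$, and it equals $\mathfrak p^{\mathbb C}$ if $\varphi=0$. The groups $H^0(Z)$ and $H^1(Z)$ inject into the hypercohomology, so they vanish. A $\varphi$-invariant subbundle of a harmonic bundle has degree at most $0$ [S]. By Riemann–Roch and (9),
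$$(g-1)\operatorname{rk}Z=\deg|Z|<\deg Z\le0.$$
Hence $g=0$, and $|Z|$ is a sum of copies of $\mathcal O(-1)$. The same holds for its direct summand $|Z_1|$, where $Z_1=Z\cap\mathfrak p_1$.

**Step 4: if $n\ge2d$, then $H^0(U)=0$.** For a piece $V$, let $e(V)$ be the largest degree of a line summand of $|V|$, with $e(0)=-\infty$. We claim that
$$e(V)\ge0\quad\Longrightarrow\quad e(V^\sharp)\ge e(V)-1. \tag{10}$$
Indeed, a nonzero section of the summand $\mathcal O(e(V))$ does not commute with $\varphi$, because $\mathbb H^0=0$. So the bracket $|Z_1|\otimes\mathcal O(e(V))\to|V^\sharp|$ is nonzero.

Suppose $H^0(U)\ne0$. Among the pieces of $U$ that have sections, choose $V$ with the largest index, and put $e=e(V)$. If $V\ne\mathfrak k_{-2}$, then $V^\sharp$ or $V^{\sharp\sharp}$ lies in $U$, so (10) gives $e\le1$. If $V=\mathfrak k_{-2}$, then $V^{\sharp\sharp\sharp}=\mathfrak p_1\subset U$, so $e\le2$. In this second case also $\operatorname{rk}V\le d/2$.

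By (9), (10) and acyclicity,
$$n-2+e\le h^0(V^\sharp\otimes K_S)=h^0(V)\le(e+1)\operatorname{rk}V.$$
Since $\operatorname{rk}V\le d-1$, every case gives $n<2d$. This is a contradiction.

**Step 5: the complex structure.** Let $n\ge2d$. We now also have
$$H^1(U)^*=H^0(U^\sharp\otimes K_S)\cong H^0(U)=0.$$
So $|U|$ is a sum of copies of $\mathcal O(-1)$. The forms $B(\cdot,\cdot)$ and $B([\cdot,\cdot],\cdot)$ on $|U|$ vanish at the cone points, so they take values in $\mathcal O(-n)$. Since $n>3$, both are zero.

The first vanishing gives $\mathfrak p_j=0$ for $|j|<1$. Thus $\mathfrak p^{\mathbb C}=\mathfrak p^+\oplus\overline{\mathfrak p^+}$, where $\mathfrak p^+=\mathfrak p_{\ge1}$ is maximal isotropic. The second gives $[\mathfrak p^+,\mathfrak p^+]=0$. Then $B([\mathfrak k,\mathfrak p^+],\mathfrak p^+)=0$, so $\mathfrak p^+$ is $K$-invariant.

Hence $G$ is Hermitian. The harmonic map is holomorphic for the complex structure $\mathfrak p^+$, because $\varphi$ takes values in $\mathfrak p^+$. Its bundle $N_f$ is $|\mathfrak p^+|\cong\mathcal O(-1)^r$. Proposition 2 finishes the proof. ∎

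## 7. Arbitrary boundary classes

The twisting argument in the next lemma extends one from [DT].

**Lemma 9.**

1. Let a simple closed curve $\gamma$ separate $\Sigma$ into two surfaces of negative Euler characteristic. Then $\rho(\gamma)\in E$ for a dense set of $\rho\in\mathcal B(\Sigma)$. If $g=0$, this holds for all $\rho\in\mathcal B(\Sigma)$.
2. Let $\Sigma'$ be obtained by removing from $\Sigma$ subsurfaces that are each attached along one curve. If $\rho\in\mathcal B(\Sigma)$ sends these curves into $E$, then $\rho|_{\Sigma'}\in\mathcal B(\Sigma')$.

*Proof.* (1) Call a representation *big* if its adjoint image generates the same associative algebra as $\mathrm{Ad}(G)$. That algebra contains $\mathrm{ad}\,\mathfrak g$. So the conjugation orbit map of a big representation is proper.

Big pairs form a nonempty Zariski open subset of $G^2$. On each side of $\gamma$ there are two loops whose images, as $\rho$ varies, fill a subset of $G^2$ with nonempty interior. One can take a handle, or else a peripheral loop and $\gamma$. So a dense set of $\rho$ is big on both sides.

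For such a $\rho\in\mathcal B(\Sigma)$, conjugate one side by an element $u$ of the identity component of $Z_G(\rho(\gamma))$. The resulting representations have closed orbits and lie over one compact component. They become uniformly bounded after conjugation by suitable elements $h_u$. Bigness of the two sides bounds $h_u$ and $h_uu$. So the centralizer, which has finitely many components, is compact, and $\rho(\gamma)\in E$.

By continuity, $\rho(\gamma)$ has eigenvalues of modulus one for all $\rho\in\mathcal B(\Sigma)$. If $g=0$, then $\gamma$ belongs to a free basis, so $\rho\mapsto\rho(\gamma)$ is an open map. Since $\mathcal B(\Sigma)$ is open, §2 gives $\rho(\gamma)\in E$.

(2) Any path in the relative representation space of $\Sigma'$ that starts at $\rho|_{\Sigma'}$ extends to $\Sigma$, by conjugating $\rho$ on each removed piece. So the component of $\rho|_{\Sigma'}$ lies in the image of the compact component of $\rho$. ∎

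*Proof of Theorem A(1).* For $\Sigma_{1,1}$, apply Proposition 8. Otherwise, cut off a one-holed torus. If $\mathcal B(\Sigma)\ne\emptyset$, Lemma 9 gives an element of $\mathcal B(\Sigma_{1,1})$ with stably elliptic boundary. This contradicts Proposition 8. ∎

*Proof of Theorem A(3).* Proposition 8 covers stably elliptic boundary classes. Let $n>4d$. We show that $\rho(c_1)$ has eigenvalues of modulus one for every $\rho\in\mathcal B(\Sigma)$. The same then holds for each $c_i$. Openness of $\mathcal B(\Sigma)$ gives $\rho(c_i)\in E$, and Proposition 8 applies.

Put $s=2d$. Group $c_2,\dots,c_n$ into $s$ consecutive blocks, each of size at least two. By Lemma 9, restriction gives a tuple
$$(a,b_1,\dots,b_s)\in\mathcal B(\Sigma_{0,s+1}),\qquad a=\rho(c_1),\quad b_j\in E.$$
Let $\mathcal M$ be the connected set of tuples lying over its compact component. By Lemma 9 again, throughout $\mathcal M$ we have $ab_1\in E$ and $(ab_1,b_2,\dots,b_s)\in\mathcal B(\Sigma_{0,s})$. By Proposition 8, $G$ is Hermitian. By connectedness, all these shorter tuples are supra-maximal for one fixed complex structure.

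The continuous invariant function $\Theta(ab_1)$ attains a minimum on $\mathcal M$. Take a minimizing tuple, conjugated so that $ab_1$ fixes $o$. Let $e^vo$ be the fixed point of $b_1$. We claim that $v=0$.

By (1) and Proposition 2, at most $2r$ of $b_2,\dots,b_s$ lie outside $E^+$. Since $d\ge2r+1$, at least $m=2r+1$ of them lie in $E^+$. After a braid move on $b_2,\dots,b_s$, we may assume that these are $b_2,\dots,b_{m+1}$. Let $w$ be their product. By Proposition 3 and Lemma 4(3), their logarithms form a point of $P$.

Suppose $v\neq0$. Lemma 1 deforms $a$ and $b_1$ within their classes so that their product becomes $ab_1e^{-tq(v)}$. By Corollary 7, for small $\delta>0$ the set
$$\{(t,X)\in[0,\delta]\times(P\cap\mathbb O):\ \Pi(X)=e^{tq(v)}w\}$$
is compact and maps onto $[0,\delta]$ with connected fibres. So it is connected. Use it to deform $b_2,\dots,b_{m+1}$ within their classes, and leave the later entries unchanged.

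The total product remains $1$, so we obtain a connected family in $\mathcal M$. Along it, $\Theta(ab_1)$ decreases by $t\operatorname{tr}H_{q(v)}$, which is positive for $t>0$. This contradicts minimality.

Hence $v=0$, and $a$ fixes $o$. The eigenvalues of $a$ are constant on $\mathcal M$, so those of $\rho(c_1)$ have modulus one. ∎
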